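\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{namedone}{Theorem~1}
\newtheorem*{namedtwo}{Theorem~2}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}
\title{Graphs with $\chi=\Delta\ge 11$ contain $K_\Delta$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Borodin--Kostochka Conjecture asserts that every graph with
$\chi\ge\Delta\ge 9$ contains $K_\Delta$. We prove it for all $\Delta\ge 11$,
which leaves only $\Delta=9$ and $\Delta=10$. It was previously known for
$\Delta\ge 750$. The proof uses neither probability nor computation. We split a
minimal counterexample into two parts and color each part using the
Kostochka--Yancey bound on the size of critical graphs.
\end{abstract}

\section{Introduction}

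We prove the following theorem. As usual, $\chi$ is the chromatic number of a
graph, $\Delta$ is its maximum degree, and $\omega$ is its clique number.

\begin{thm}\label{main}
Every graph with $\chi\ge\Delta\ge 11$ has $\omega\ge\Delta$.
\end{thm}

Known reductions allow us to deduce Theorem~\ref{main} from a statement about a
single value of $\Delta$. Most of the paper is spent proving that statement.

\begin{thm}\label{eleven}
If $\Delta(G)\le 11$ and every triangle of $G$ has at most $7$ common
neighbors, then $G$ is $10$-colorable.
\end{thm}

By Brooks' Theorem~\cite{Brooks}, $\chi\le\max\{\omega,\Delta\}$ when
$\Delta\ge3$. In 1977, Borodin and Kostochka~\cite{BK} conjectured that
$\chi\le\max\{\omega,\Delta-1\}$ when $\Delta\ge 9$. The bound fails at
$\Delta=8$, since the strong product of $C_5$ and $K_3$ has $\chi=\Delta=8$ and
$\omega=6$. Theorem~\ref{main} proves the conjecture for all but two values of
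$\Delta$. We do not settle $\Delta=9$ or $\Delta=10$, and in the final section
we explain why.

Earlier work on general graphs followed two lines. The first assumes that
$\Delta$ is large and colors at random. Reed~\cite{Reed} proved the conjecture
for $\Delta\ge10^{14}$. Liu, Sun, Wang, and Zeng~\cite{LSWZ} lowered the
threshold to $5.3\times10^6$, and Chen~\cite{Chen} lowered it to $750$ with a
computer-assisted proof. The second line settles for a smaller clique in a
graph with $\chi\ge\Delta$. Kostochka~\cite{Kostochka} found $K_{\Delta-28}$.
Cranston and Rabern~\cite{CRbig}, building on the method of
Mozhan~\cite{Mozhan}, found $K_{\Delta-3}$ when $\Delta\ge13$. Our starting
point is~\cite{CRbig}, and Theorem~\ref{main} obtains the full $K_\Delta$ under
a weaker hypothesis. In particular, it settles the cases $\Delta\in\{11,12\}$
of Conjecture~1 of that paper, and all cases $\Delta\ge 11$ of its
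Conjecture~3.

A \emph{$j$-clique} is a set of $j$ pairwise adjacent vertices. We write $E_j$
for the edgeless graph on $j$ vertices and $\vee$ for the join. We abbreviate
$S\cup\{v\}$ to $S+v$ and $S\setminus\{v\}$ to $S-v$. A \emph{common neighbor}
of a set is a vertex adjacent to all of it. A graph is \emph{$k$-critical} if
it has chromatic number $k$ and all its proper subgraphs are
$(k-1)$-colorable.

\section{Overlapping Cliques}

Until Theorem~\ref{eleven} is proved, $G$ is a counterexample to it with the
fewest vertices. We refer to the hypothesis on triangles as (T). We will divide
$G$ into two $5$-colorable parts, so we first study how its $6$-cliques
overlap.

A graph $H$ is \emph{$d_1$-choosable} if it can be properly colored from any
lists with $|L(v)|=d_H(v)-1$. No nonempty induced subgraph $H$ of $G$ is
$d_1$-choosable, because a $10$-coloring of $G-H$ leaves at least $d_H(v)-1$
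colors at each $v\in V(H)$. We need two known facts. Both are also proved
in~\cite[Section~3]{CRbig}.

\begin{lemma}\label{known}
\leavevmode
\begin{enumerate}
\item[(a)] \textup{(Small Pot Lemma~\cite{Kierstead,RS})} To show that $H$ is
$d_1$-choosable, it suffices to consider lists with fewer than $|H|$ colors in
total.
\item[(b)] \textup{(\cite{CRequiv})} If $K_4\vee J$ is not $d_1$-choosable,
then $\omega(J)\ge|J|-1$ or $J\in\{E_3,K_{1,3}\}$.
\end{enumerate}
\end{lemma}

The next lemma packages the color-saving arguments of~\cite{CRequiv,CRbig}.

\begin{lemma}\label{tool}
Let $H$ have $n$ vertices, one of which, $u$, is adjacent to all the others.
Let $ab$ and $cd$ be disjoint nonadjacent pairs with
\[d_H(a)+d_H(b)\ge n+2\quad\text{and}\quad d_H(c)+d_H(d)\ge n+1.\]
Suppose that $H'=H-\{u,a,b,c,d\}$ is connected and contains a common neighbor
of each pair. Then $H$ is $d_1$-choosable.
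\end{lemma}

\begin{proof}
By Lemma~\ref{known}(a), we may assume there is $\alpha\in L(a)\cap L(b)$. If
$\alpha\in L(c)\cap L(d)$, use $\alpha$ on $c$ and $d$. Otherwise use it on $a$
and $b$. After $\alpha$ is deleted, the lists of the other pair have total size
at least $n-2$. If $\alpha\in L(u)$, this exceeds $|L(u)-\alpha|$. In that case
we color the other pair alike, or give one of its vertices a color outside
$L(u)$. In every case, $L(u)$ has lost at least two fewer colors than the
number of vertices colored.

Let $w\in V(H')$ be a common neighbor of the pair colored $\alpha$. Greedily
color the rest of $\{a,b,c,d\}$, then $H'$ in order of decreasing distance from
$w$, and finally $u$. Each vertex before $w$ has two uncolored neighbors at its
turn, and $w$ has an uncolored neighbor and two neighbors colored alike.
\end{proof}

\begin{defn}
A \emph{big clique} is a maximal clique with at least $6$ vertices. Relate two
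big cliques if they share at least $4$ vertices, and take the transitive
closure. The union of an equivalence class is a \emph{block}.
\end{defn}

Rabern~\cite{Rdense} obtained a description like the following for larger
cliques. In our setting distinct blocks may intersect.

\begin{lemma}\label{shape}
Each block is one of the following: a clique on at most $10$ vertices; a clique
$K$ on at most $9$ vertices together with one vertex adjacent to at least $5$,
but not all, vertices of $K$; or a set inducing $K_5\vee E_3$.
\end{lemma}

\begin{proof}
If two big cliques share $4$ vertices, then by Lemma~\ref{known}(b) their union
becomes a clique when some vertex is deleted. So a smallest one of the two has
just one vertex outside the other, and they share at least $5$ vertices. Let
$K$ be a largest clique in its class. By induction along the relation, every
other member of the class has the form $(N(x)\cap K)+x$, where $x\notin K$ has
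at least $5$ neighbors in $K$. By (T), $|K|\le10$, and $|K|\le9$ if such an $x$
exists.

Suppose there are two such vertices, $x$ and $y$. They have a common neighbor
$u\in K$. If they have at most three common neighbors in $K$, choose $a,b\in K$
with $a\in N(y)\setminus N(x)$ and $b\in N(x)\setminus N(y)$. Then
Lemma~\ref{tool} applies to $K+x+y$ with the pairs $xa$ and $yb$, a
contradiction. So Lemma~\ref{known}(b) applies to $K+x+y$. The choice of $K$
excludes the outcome $\omega(J)\ge|J|-1$. Hence $J=K_{1,3}$, and $K+x+y$
induces $K_5\vee E_3$. A third such vertex would give $K_5\vee E_4$, which
Lemma~\ref{known}(b) forbids.
\end{proof}

\begin{defn}
A vertex of a block $V$ is \emph{central} if it is adjacent to the rest of $V$.
A block inducing $K_5\vee E_2$ is a \emph{kite}, and its two noncentral
vertices are its \emph{leaves}. A vertex $t$ is an \emph{exit} of $V$ if some
$6$-clique meets $V$ in exactly $\{t\}$. Two vertices $t,y$ are \emph{twins} in
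$V$ if some $6$-clique meets $V$ in exactly $\{t,y\}$. A vertex $u$ is
\emph{double} if two $6$-cliques meet in exactly $\{u\}$.
\end{defn}

We use the following consequences of Lemma~\ref{shape} without comment. A block
$V$ has at least $5$ central vertices. A vertex of $V$ adjacent to two
nonadjacent vertices of $V$ is central. Every clique in $V$ with at most $6$
vertices extends to a $6$-clique in $V$. Every $6$-clique lies in one block and
meets each other block in at most $3$ vertices. An exit has at most $6$
neighbors in $V$, and a vertex with a twin has at most $7$. Exits and twins of
leaves are double.

\begin{lemma}\label{overlap}
Let $C$ be a $6$-clique in a block $V$.
\begin{enumerate}
\item[(a)] No $6$-clique of another block contains two central vertices and a
noncentral vertex of $V$.
\item[(b)] If $D$ is a $6$-clique with $|C\cap D|=1$, then $|D\cap V|\le2$.
\item[(c)] A double vertex lies in exactly two blocks.
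\item[(d)] Each $y\in V\setminus C$ has at most one twin in $C$.
\item[(e)] Let $t$ be an exit of $V$ or a twin of a leaf of $V$, and let $V'$
be its other block. Then no triangle in $V\cap V'$ contains $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose a $6$-clique $D$ meets $V$ in $\{t,t',y\}$, with only $y$
noncentral. Choose a nonneighbor $k\in V$ of $y$ and two more central vertices
$w,w'$. The vertex $w$ has a nonneighbor $o\in D\setminus V$, since otherwise
the clique $D+w$ would have four vertices in $V$. Now Lemma~\ref{tool} applies
to $\{t,t',y,k,w,w',o\}$, with $u=t$ and the pairs $yk$ and $wo$.

(b) Suppose $C\cap D=\{u\}$ and $D\cap V=\{u,y,y'\}$. By (T), one of $y,y'$,
say $y$, has a nonneighbor $k\in C$. So $u$ is central and $y$ is not. By (a),
$y'$ is not central either. Since $u$ has at most one neighbor outside
$C\cup D$, the set $C-u$ contains at least three central vertices. Let $w$ be
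one of them, and choose a nonneighbor $o\in D\setminus V$ of $w$ as in (a). In
$G[C\cup D]$, the degrees of $y,k,w,o$ are at least $8,5,7,5$. So
Lemma~\ref{tool} applies with the pairs $yk$ and $wo$.

(c) Let $C\cap D=\{u\}$. The cliques $C$ and $D$ lie in different blocks.
Suppose a $6$-clique $E$ of a third block contains $u$. Then
$E=\{u,a,a',b,b',z\}$, where $a,a'\in C$ and $b,b'\in D$, and
$N[u]=(C\cup D)+z$. The vertex $a$ has at most one neighbor in $D\setminus E$,
since otherwise some $6$-clique would share at least four vertices with both
$D$ and $E$. Choose nonneighbors $d,d'\in D\setminus E$ of $a$, and similarly a
nonneighbor $c\in C\setminus E$ of $b$.

Color $G-N[u]$ with $10$ colors, and let $L$ give the colors still available.
The lists of $a,b$ have size at least $7$, and those of $c,d,d',z$ have size at
least $4$. It suffices to color some vertices other than $a',b',u$ so that
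$N(u)$ has two repetitions and $N(b')$ has one. We can then finish greedily,
ending with $a',b',u$.

The sets $L(a)\cap L(d)$ and $L(b)\cap L(c)$ are nonempty, so we are done
unless both equal $\{\alpha\}$ for one color $\alpha$. Then
$|L(c)|=|L(d)|=4$, which forces $c,d,z$ to be pairwise nonadjacent. If
$\alpha\in L(z)$, use $\alpha$ on all three. Otherwise two of their lists share
a color $\gamma\ne\alpha$, since $3+3+4>9$. Use $\gamma$ on those two vertices.
If they are $c,z$, use $\alpha$ on $a,d$. If they are $d,z$, use $\alpha$ on
$b,c$. If they are $c,d$, then $\gamma\notin L(a)$, and we color $a,d'$ alike.

(d) Suppose $O+t+y$ and $O'+t'+y$ are $6$-cliques, where $t,t'\in C$ are
distinct and $O,O'$ are disjoint from $V$. Since $y$ has at least $5$ neighbors
in $V$, we have $|O\cup O'|\le6$. If $t$ has a nonneighbor $o'\in O'$ and $t'$
has a nonneighbor $o\in O$, then Lemma~\ref{tool} applies to
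$O\cup O'\cup\{y,t,t'\}$, with $u=y$ and the pairs $to'$ and $t'o$. So we may
assume $O\subseteq N(t')$. By (T) for $\{t,t',y\}$, the vertex $y$ has a
nonneighbor in $C$. Thus $t$ and $t'$ are central and $y$ is not, contrary to
(a).

(e) If $t$ is an exit, extend the triangle to a $6$-clique of $V$. This clique
meets some $6$-clique of $V'$ only in $t$, but has three vertices in $V'$,
contrary to (b). If $t$ is a twin of a leaf $y$, the triangle contains another
central vertex $t'$. Then $\{t,t',y\}$ extends to a $6$-clique of $V'$,
contrary to (a).
\end{proof}

\section{Optimal Partitions}

Lov\'asz~\cite{Lovasz} observed that a partition with the fewest edges inside
its parts has small degrees inside its parts. Catlin~\cite{Catlin},
Mozhan~\cite{Mozhan}, and Cranston and Rabern~\cite{CRbig} obtain colorings by
moving vertices between the parts of such partitions. In~\cite{Mozhan,CRbig}
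the parts stay colored, apart from one vertex, and the moves may end in a large
clique. We instead forbid $K_6$ in both parts from the start, and color only at
the end.

Here is the plan. Suppose a vertex $v$ has $6$ neighbors in its own part. It
can stay there only because its other $5$ neighbors form a clique $Q$.
Exchanging $v$ with a vertex $t\in Q$ does not increase the number of edges
inside the parts. We will use these exchanges to spread out the vertices of
degree $6$ so that neither part has a $6$-critical subgraph.

The difficulty is that $t$ may complete another $6$-clique when it moves. We
then have to move a vertex of that clique too, and this can cost an edge. To
pay for it, we charge one unit for certain $5$-cliques, called targets. The
charges let us prove that $Q$ always has enough vertices that are free to move.

\begin{defn}\label{gates}
We give some blocks $V$ one or two sets of exits, called \emph{gates}.
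\begin{enumerate}
\item[(1)] If $V$ is a $6$-clique with at most one nonexit, its gate consists
of the exits that are not twins of a nonexit.
\item[(2)] If $V$ is a kite in which at most one central vertex is neither an
exit nor a twin of a leaf, its gate consists of the central exits that are not
twins of leaves.
\item[(3)] Let $V$ be a $7$-clique with at least two exits. If it has at least
five exits, and at most one vertex is neither an exit nor a twin of an exit,
divide the exits into two gates of size at least $2$ without separating twins.
Otherwise its exits form one gate.
\end{enumerate}
\end{defn}

By Lemma~\ref{overlap}(e), an exit of a block that is a clique has at most one
twin, so the division in (3) is possible. Every gate has at least two vertices.
For (2) this follows from Lemma~\ref{overlap}(d). For (1), the $6$-cliques that
witness different twins of the nonexit lie in different blocks, by
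Lemma~\ref{overlap}(e). They give $4$-subsets of its at most six neighbors
outside $V$, and any two of these share at most two vertices. So it has at most
three twins. Lemma~\ref{overlap}(e) also gives the following.

\begin{quote}
$(*)$\quad If $V$ has a gate and some $6$-clique meets $V$ in exactly three
vertices, then $V$ is a $7$-clique and none of the three is an exit.
\end{quote}

By Lemma~\ref{overlap}(c), each vertex is in at most two gates. So Hall's
Theorem gives distinct representatives for the gates, which we now fix.

\begin{defn}
The representative of a gate is its \emph{key}, and the block of the gate is
the \emph{home} of the key. A $5$-clique $S$ is a \emph{target} with key $x$ if
$x$ is a key and a common neighbor of $S$, the home of $x$ is disjoint from
$S$, and every common neighbor of $S+x$ lies in the home of $x$.
\end{defn}

A target $S$ with key $x$ lies in just one block, that of $S+x$. By
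Lemma~\ref{overlap}(b), the key has at most $7$ neighbors in that block.

\begin{defn}
Let $C$ be a $6$-clique in a block $V$. A vertex $t\in C$ is \emph{safe} for
$C$ if
\begin{enumerate}
\item[(S1)] no $6$-clique meets $C$ in exactly $\{t\}$;
\item[(S2)] $C-t$ is not a target; and
\item[(S3)] if $V$ is a kite, then $t$ is not a twin of a leaf.
\end{enumerate}
The vertex $t$ is \emph{shy} if it satisfies (S1) but not (S2).
\end{defn}

If (S1) fails, then by Lemma~\ref{overlap}(b) the vertex $t$ is an exit or a
twin of a vertex in $V\setminus C$. Suppose $t$ is shy, and let $x$ be a key of
$C-t$. By (S1), $t$ is not in the home of $x$. Hence $x\in V\setminus C$ and
$x$ is not adjacent to $t$. So \emph{a shy vertex is the unique noncentral
vertex of $C$}.

\begin{lemma}\label{twosafe}
If a $6$-clique $C$ contains no gate of its block $V$, then at least two
central vertices are safe for $C$.
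\end{lemma}

\begin{proof}
If $V$ is a $6$-clique or a kite, then $C$ contains all central vertices. So
$V$ has no gate, and we are done by Definition~\ref{gates}.

Let $V=C+y$ be a $7$-clique. If $V$ has no gate, then at most one exit and one
twin of $y$ are unsafe, so four vertices are safe. Otherwise $V$ has just one
gate, and it contains $y$. If $V$ has at most four exits, then at most $3+1$
vertices of $C$ are unsafe. If it has more, then two vertices are neither exits
nor twins of exits, and these are safe.

If $|V|=8$, then $C$ has at least four central vertices. None is an exit, and
at most two are twins of vertices in $V\setminus C$. If $|V|\ge9$, then $C$ has
at least two central vertices, and all of them are safe.
\end{proof}

\begin{defn}
Let $P$ be a partition of $V(G)$ into two parts. A set is \emph{monochromatic}
if it lies in one part, and $P$ is \emph{valid} if no $6$-clique is
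monochromatic. A gate of a block $V$ is \emph{jammed} if $V$ contains no
monochromatic target and one part contains both the gate and a $4$-clique of
$V$. Let $e(P)$ count the monochromatic edges, let $\tau(P)$ count the blocks
that contain a monochromatic target, and let $\theta(P)$ count the jammed
gates. A valid partition is \emph{optimal} if it minimizes
$(e+\tau,\ \theta,\ e)$ lexicographically among valid partitions.
\end{defn}

To see that a valid partition exists, color $G-v$ with $10$ colors. It suffices
to find five colors that are not the colors of a $5$-clique in $N(v)$, and to
put $v$ with those five classes. Suppose there are no such colors. Then nine
colors appear exactly once on $N(v)$, on a clique $K$, and the tenth appears
once or twice. If each neighbor of the tenth color has a nonneighbor in $K$,
then any five colors including the tenth and those of these nonneighbors will
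do. Otherwise $G$ contains $K_{11}$, contrary to (T).

A vertex is \emph{heavy} if it has at least $6$ neighbors in its own part.

\begin{lemma}\label{heavy}
In an optimal partition, a heavy vertex $v$ has exactly $6$ neighbors in its
own part, and its other neighbors form a $5$-clique.
\end{lemma}

\begin{proof}
If not, then moving $v$ keeps the partition valid and lowers $e$. Any two new
monochromatic $5$-cliques share four vertices, so at most one block gains a
monochromatic target. By optimality, some target $S$ containing $v$ becomes
monochromatic, and no block ceases to be counted by $\tau$. It suffices to show
that no gate becomes jammed.

Suppose a gate of $V$ does. Then $v\in V$ and $S\not\subseteq V$, and the part
in question is the new part of $v$. There $v$ has at most one neighbor outside
$S$. If $V$ is a $7$-clique, then $|S\cap V|=3$, so by $(*)$ this part contains
at most one exit of $V$, a contradiction. Otherwise, by $(*)$, $v$ has at most
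two neighbors of $V$ in this part. So $v$ is not in the $4$-clique, and $v$ is
not central. Hence $v$ is not in the gate, which was therefore jammed already.
\end{proof}

Borrowing a word from~\cite{CRbig}, we call the $5$-clique $Q$ in
Lemma~\ref{heavy} the \emph{club} of $v$. Since the partition is valid, $v$
satisfies (S1) for $Q+v$. In particular, $v$ is not an exit of the block of
$Q+v$.

\begin{lemma}\label{move}
Let $w$ satisfy \textup{(S1)} for a $6$-clique $C$ in a block $V$. Let $P$ be a
valid partition with $w$ in one part and $C-w$ in the other.
\begin{enumerate}
\item[(a)] No monochromatic target contains $w$.
\item[(b)] Suppose all neighbors of $w$ outside $C$ are in the part of $w$, and
form $P'$ by moving $w$. If a gate of a block other than $V$ is jammed in $P'$,
then it is jammed in $P$. The converse holds if $w$ satisfies \textup{(S3)}.
\end{enumerate}
\end{lemma}

\begin{proof}
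(a) Suppose $S$ is such a target, with key $x$. By (S1), the clique $D=S+x$
meets $C$ in $\{w,x\}$. Neither $C$ nor $D$ lies in the home of $x$, since both
contain $w$. By Lemma~\ref{overlap}(c) they lie in the same block. But then $x$
has at least $9$ neighbors in the block of $S$.

(b) Let $\Gamma$ be a gate of a block $W\ne V$. We may assume that $w$ lies in
a big clique $K\subseteq W$. No monochromatic target of $W$ contains $w$ in
either partition. By $(*)$, the set $K\setminus C$ has at least four vertices,
and these lie in the part opposite $C-w$. The part containing $C-w$ has at most
three vertices of $W$ in either partition. So, when $W$ has no monochromatic
target, $\Gamma$ is jammed exactly when it lies in the part opposite $C-w$.
This proves the first assertion.

The converse can fail only if $\Gamma\cap C=\{w\}$. Then $w$ is a central exit
of $W$. By (S1) and Lemma~\ref{overlap}(e), $C\cap W=\{w,y\}$ for some $y$. By
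(S1), every $6$-clique of $W$ through $w$ contains $y$. So $W$ is a $6$-clique
or a kite, and $y$ is central. If $W$ is a $6$-clique, then $y$ is an exit
because $w\in\Gamma$. Its only twin is $w$, so $y\in\Gamma$, a contradiction.

Thus $W$ is a kite. By Lemma~\ref{overlap}(e), $V\cap W=\{w,y\}$ and $y$ is not
a twin of a leaf of $W$. Since $y\notin\Gamma$, it is not an exit of $W$. The
neighbors of $w$ outside $W$ form a $5$-clique $R\subseteq V$, and so $y$ has a
nonneighbor in $R$. Hence $w$ is central in $V$, and $V=R+w+y$ is a kite with
leaf $y$. Since $w$ and $y$ are twins in $V$, (S3) fails.
\end{proof}

\begin{lemma}\label{swap}
Let $v$ be heavy in an optimal partition, with club $Q$, and let $t\in Q$ be
safe for $Q+v$. Then $t$ has no neighbor outside $Q$ in its own part.
Exchanging $v$ and $t$ gives an optimal partition in which $t$ is heavy with
club $Q-t+v$.
\end{lemma}

\begin{proof}
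The new partition is valid by (S1). Moving $v$ lowers $e$ by $1$, and then
moving $t$ raises it by at most $1$. By (S2) and Lemma~\ref{move}(a), no target
becomes monochromatic. By optimality, $e$ and $\tau$ are unchanged, which gives
the claims about $t$. By Lemma~\ref{move}(b), applied to $v$ and then to $t$,
no gate of another block becomes jammed. No gate of the block of $Q+v$ becomes
jammed, since neither $v$ nor $t$ is an exit of that block.
\end{proof}

The next lemma is the reason for introducing gates and targets.

\begin{lemma}\label{chain}
If $v$ is heavy in an optimal partition $P$, with club $Q$, then $Q+v$ contains
no gate of its block.
\end{lemma}

\begin{proof}
Suppose it does. We move vertices $u_0=v,u_1,u_2,\ldots$ one at a time, and we
write $P_i$ for the partition just after $u_i$ moves. Throughout, $u_i$ has at
most $6$ neighbors in its part of $P_i$, and every monochromatic $6$-clique of
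$P_i$ contains $u_i$.

If $P_i$ is valid, we stop. Otherwise let $C_i$ be a monochromatic $6$-clique,
and let $V_i$ be its block. If $C_i$ contains a gate of $V_i$, let $u_{i+1}$ be
its key. If not, let $u_{i+1}\ne u_i$ be a central safe vertex, from
Lemma~\ref{twosafe}. Every monochromatic $6$-clique lies in $V_i$. Each one
contains the central vertex $u_{i+1}$, since no $7$-clique is monochromatic. So
the stated properties persist.

Moving a safe vertex ends the process. Hence, if the process continues at time
$i\ge1$, then $u_i$ is a key with home $V_{i-1}$. That block has at most two
vertices in the new part of $u_i$, so $V_i\ne V_{i-1}$ and $u_{i+1}\ne u_i$.
Also $u_1\ne u_0$, since $v$ is not an exit of $V_0$.

For $i\ge1$, a neighbor of $u_i$ is \emph{extra} if it lies in the part that
$u_i$ leaves but not in $C_{i-1}$. An extra neighbor is \emph{outer} if it is
not in $V_{i-1}$. When a key $u_i$ has no outer neighbor, a $6$-clique meeting
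$V_{i-1}$ in exactly $\{u_i\}$ is monochromatic in $P_i$. In that case we
choose this clique as $C_i$.

\begin{claim}\label{nottarget}
The set $C_i-u_{i+1}$ is not a target.
\end{claim}

By (S2), we may assume that $t=u_{i+1}$ is the key of a gate inside $C_i$.
Suppose $C_i-t$ is a target with key $x$, whose home is $W$. Then $x\ne t$.
Since $t$ is central, $V_i=C_i+x$ is a $7$-clique, and $W\cap V_i=\{t,x\}$. As
$t$ is an exit of $V_i$, some $6$-clique of $W$ avoids $x$. As $x$ is central
in $W$, the block $W$ is a $7$-clique. So $x$ is an exit of $V_i$ and a twin of
$t$. Thus $x$ is in the same gate of $V_i$ as $t$, although $x\notin C_i$. This
proves the claim.

\begin{claim}\label{tight}
The process ends by moving a safe vertex $u_k$. No $u_i$ has an extra neighbor,
$Q$ is not a target, and $e(P_k)+\tau(P_k)=e(P)+\tau(P)$.
\end{claim}

Let $\tau_i$ count the blocks containing a target that is monochromatic in
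$P_i$ and avoids $u_i$. For $i\ge 0$, put
\[m_i=e(P_i)+\tau_i+\varepsilon_i,\]
where $\varepsilon_i=1$ if $i=0$ or $u_i$ has an outer neighbor, and
$\varepsilon_i=0$ otherwise. Then $m_0\le e(P)+\tau(P)$. If $u_{i+1}$ has $j$
extra neighbors, then $e(P_{i+1})-e(P_i)\le1-2j$. A target that counts at time
$i+1$ but not at time $i$ contains $u_i$. It has at least four vertices in
$C_i$, so it lies in $V_i$.

Suppose $\varepsilon_i=1$. Then $u_i$ has only five neighbors in its part, so
Claim~\ref{nottarget} gives $\tau_{i+1}\le\tau_i$. Hence
$m_{i+1}-m_i\le\varepsilon_{i+1}-2j$.

Suppose $\varepsilon_i=0$. A common neighbor of $C_i$ lies in the part that
$u_i$ left, and hence in $V_{i-1}$. So $C_i-u_i$ is a target with key $u_i$,
and $V_i$ is already counted by $\tau_i$. Thus $\tau_{i+1}\le\tau_i$. If
$u_{i+1}$ has no extra neighbor in $V_i$, then the only monochromatic
$5$-clique of $V_i-u_{i+1}$ is $C_i-u_{i+1}$, so $\tau_{i+1}<\tau_i$. It
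follows that $m_{i+1}-m_i$ is at most $0$ when $j=0$ and at most $-1$ when
$j>0$.

In both cases $m_{i+1}\le m_i$, strictly if $j>0$. So only finitely many moves
have extra neighbors. After them $\tau_i$ eventually falls at each step, and so
the process ends, say at $P_k$.

We have $e(P_k)+\tau(P_k)\le m_k$. If $u_k$ is safe, this follows from
Lemma~\ref{move}(a). If $u_k$ is the key of a gate in $C_{k-1}$, then it has an
outer neighbor, and only its other block can have a monochromatic target
through it. By optimality all the $m_i$ equal $e(P)+\tau(P)$. So there are no
extra neighbors, and $u_k$ is safe. Finally, if $Q$ were a target, then
$\tau_1<\tau_0$ and $m_1<m_0$. This proves the claim.

\begin{claim}\label{unjam}
Fewer gates of $V_0$ are jammed in $P_1$ than in $P$. For $1\le i<k$, no gate
of $V_i$ is jammed in $P_{i+1}$.
\end{claim}

Since the central vertex $u_{i+1}$ has no extra neighbor, a gate of $V_i$ that
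is jammed in $P_{i+1}$ lies in $C_i-u_{i+1}$. Every gate of $V_0$ inside $C_0$
lies in $Q$, and it is jammed in $P$ because $Q$ is not a target. One of these
gates contains $u_1$, which proves the first assertion.

If the second assertion fails, then $C_i$ contains two gates of $V_i$. So
$V_i=C_i+y$ is a $7$-clique and $y$ is not an exit. Since $C_i-u_i$ is a target
with key $u_i$, we have $V_i\cap V_{i-1}=\{u_i,y\}$. The block $V_{i-1}$ is not
a $7$-clique, since then $y$ would be an exit of $V_i$. Also $y$ is not a leaf
of $V_{i-1}$, because its twin $u_i$ is in the gate. So every $6$-clique of
$V_{i-1}$ contains both $u_i$ and $y$. Both are exits of $V_{i-1}$, so they lie
in no third block. Thus, in $V_i$, neither is an exit or a twin of an exit. By
Definition~\ref{gates}, $V_i$ does not have two gates. This proves the claim.

\medskip
The vertex $u_i$ lies only in $V_{i-1}$ and $V_i$ when $1\le i<k$. By
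Lemma~\ref{move}(b), the first move jams no gate of a block other than $V_0$,
and the last move jams no gate of a block other than $V_{k-1}$. Applying
Claim~\ref{unjam} to the last visit to each block gives
$\theta(P_k)<\theta(P)$. With Claim~\ref{tight}, this contradicts optimality.
\end{proof}

\section{Spreading Out the Heavy Vertices}

Fix an optimal partition $(A,B)$. In this section we consider only heavy
vertices in $A$. A \emph{swap} is an exchange as in Lemma~\ref{swap} with
$v\in A$, and we continue to call the parts $A$ and $B$ afterward. Replacing
$t$ by $v$ is an isomorphism from the old $G[B]$ to the new one. We regard $Q$
and $Q-t+v$ as the same club at different times. The block of a club never
changes.

Lemmas~\ref{twosafe}, \ref{swap}, and~\ref{chain} give the following fact.

\begin{quote}
$(**)$\quad The club $Q$ of a heavy vertex contains a central vertex of its
block $V$ with no neighbor in $B\setminus Q$. Hence $V\cap B=Q$, and every
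heavy vertex in $V$ has club $Q$.
\end{quote}

Since a club changes only through its own swaps, it contains such a central
vertex at all later times too. Two heavy vertices with the same club are
adjacent, since otherwise swapping one would give the other $7$ neighbors in
$A$.

Our first step separates heavy vertices that have different clubs. As we go, we
\emph{fix} some vertices, which are never moved again. A partition is
\emph{reachable} if it can be obtained from the current one by swaps that move
no fixed vertex. A \emph{link} is an edge whose ends, in some reachable
partition, are heavy and have different clubs.

To \emph{decide} a link $xy$ in favor of $x$, we go to such a partition, swap
$y$ with an unfixed safe vertex of its club, and fix $x$ and $y$. We say that
$x$ is \emph{frozen} at its club and that $y$ is \emph{retired} to its club. A
frozen vertex is never heavy again. Indeed, $x$ has a neighbor in each of the
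two clubs that has no neighbors in $B$ outside that club, so $N(x)\cap B$ is
not a clique. For a given club, let $f$ and $r$ count its frozen and retired
vertices.

\begin{lemma}\label{manysafe}
After any sequence of decisions, if $v$ is heavy with club $Q$ in a reachable
partition, then at least $f+1$ vertices of $Q$ are safe for $Q+v$.
\end{lemma}

\begin{proof}
Let $V$ be the block of $C=Q+v$. We show that $C$ has $f+2$ safe vertices. By
Lemmas~\ref{twosafe} and~\ref{chain}, we may assume $f\ge1$. The frozen
vertices lie in $V\setminus C$, so $f\le|V|-6$. Exits of $V$ are never heavy
with this club, and so they never enter it. Hence no frozen vertex is an exit,
and each frozen vertex is adjacent to each exit in $C$.

We claim that \emph{if $C$ has a noncentral exit or a shy vertex, then
$f\le|V|-7$}. For an exit this follows from the last sentence. Let $t$ be shy,
let $x$ be a key of $C-t$, and suppose all of $V\setminus C$ is frozen. Choose
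a $6$-clique $D$ through $x$ in the home of $x$. It is disjoint from $C$. Since
$x$ was once heavy with this club, $D$ contains a second vertex $y$ of $V$. By
Lemma~\ref{overlap}(b) for $C-t+x$, we have $D\cap V=\{x,y\}$. When the later
of $x$ and $y$ was frozen, $D$ was disjoint from the club and hence
monochromatic. This contradiction proves the claim.

If $V$ is a $7$-clique, then the vertex outside $C$ is not an exit. So $V$ has
no gate, and $C$ has four safe vertices. If $V$ is a kite, then the leaf in $C$
is safe by the claim, and so are two central vertices.

Suppose $|V|=8$. At most two vertices of $C$ are twins of vertices in
$V\setminus C$, and no central vertex is an exit. By the claim, we are done
unless $C$ has two exits. In that case $C$ has four central vertices, $f=1$,
and the frozen vertex $y$ is central. It suffices to show that $y$ has no
central twin $t$. If it does, then $N[y]=N[t]=V\cup O$ for a $4$-clique $O$.
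Consider the moment when $y$ was about to be frozen. Then $O\subseteq A$, and
so $t\in B$. By $(**)$, the other end of the link lay in $O$. Its club
contained $t$, and so lay in $N[t]\cap B=V\cap B$. Thus the two ends had the
same club, a contradiction.

Suppose $|V|=9$. Only noncentral vertices can be unsafe or have twins. If $C$
has more than one noncentral vertex, then these are among the at most three
noncentral vertices of an $8$-clique. None is an exit or shy. Each unsafe one
needs its own twin outside $C$ among those three vertices. So in all cases at
most one vertex of $C$ is unsafe, and $5\ge f+2$.

If $|V|=10$, there are no twins. An exit or shy vertex is the only noncentral
vertex of $C$, and we are done by the claim.
\end{proof}

\begin{lemma}\label{links}
Some sequence of decisions leaves no links and has $r\le f+1$ at every club.
\end{lemma}

\begin{proof}
We maintain that $r\le f+1$ at every club, with equality for at most one club
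that has a link. If there is such a club, choose one of its links and favor its
end. Otherwise choose any link and favor either end. The club of the other end
has $r\le f$. By Lemma~\ref{manysafe} it has a safe vertex that is not retired,
so the decision is possible.

A decision only shrinks the set of reachable partitions, so a club with no
links never acquires one. Hence the condition is maintained. Each decision
fixes two more vertices, so the process ends.
\end{proof}

Our second step deals with heavy vertices that share a club. In a $6$-critical
graph of maximum degree at most $6$, a vertex is \emph{high} if it has degree
$6$ and \emph{low} if it has degree $5$. A \emph{high component} is a component
of the subgraph induced by the high vertices.

\begin{defn}
A $6$-critical graph of maximum degree at most $6$ is \emph{scattered} if its
high components are complete and the following holds. To each vertex $u$ in a
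high component of size at least $3$ we can assign two low neighbors, so that no
vertex is assigned twice and a vertex assigned to $u$ has no other neighbor in
the high component of $u$.
\end{defn}

\begin{lemma}\label{scatter}
Swaps lead to an optimal partition in which every $6$-critical subgraph of
$G[A]$ is scattered.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{links}. In every reachable partition, adjacent heavy vertices
now have the same club. So, in a swap of unfixed vertices $v$ and $t$, every
other heavy vertex adjacent to one of them, before or after, is adjacent to
both. Hence the set of heavy vertices changes only by replacing $v$ with $t$.

Consider a club $Q$ with $h\ge3$ heavy vertices. Together they form a clique
$K$ of size $h+5$ in a block $V$. The frozen vertices lie in $V\setminus K$, so
$r\le|V|-h-4$. Discard from $Q$ its retired vertices, the twins of vertices in
$V\setminus Q$, and one noncentral vertex if it has any. If $|V|=8$, then
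$V=K$, and we discard at most $1+3$ vertices. If $|V|=9$, then as in
Lemma~\ref{manysafe} there is at most one such twin, and we discard at most
$(5-h)+2$. If $|V|=10$, we discard at most $(6-h)+1$. So we can choose $h-2$ of
the remaining vertices. These and the $h$ heavy vertices are the $2h-2$
\emph{positions} of the club.

We can reach a partition with any prescribed $h$ positions of each such club in
$A$. To do so, swap the unwanted heavy vertices one at a time with the wanted
vertices of $Q$. We check that the latter are safe. No vertex of $K$ is an
exit. None of the chosen vertices is ever shy, since if it is noncentral then
another noncentral vertex stays in the club. If $h=3$, there is at most one
swap, and we discarded the relevant twins. If $h\ge4$, no vertex of $K$ has a
twin.

Each position has $7-h$ neighbors outside $K$. Call such a neighbor
\emph{sparse} if it is adjacent to at most $h$ positions of this club. By (T),
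a triangle in $K$ has at most $5-h$ common neighbors outside $K$. If $h=3$, a
nonsparse neighbor is adjacent to all four positions, so there are at most two.
If $h=4$, two nonsparse neighbors would share four positions, so there is at
most one. If $h=5$, there are none. Thus each position has at least two sparse
neighbors.

Form an auxiliary graph on all positions by joining two of them when some
vertex is a sparse neighbor of both. Greedily choose a maximal matching $M$
subject to covering at most $2h-4$ positions of each club, taking edges inside
clubs before all others. A club is \emph{full} if exactly $2h-4$ of its
positions are covered. The uncovered positions of clubs that are not full form
an independent set in the auxiliary graph. For different clubs this is clear.
Within a club it holds because the number of covered positions was even when we
finished taking edges inside clubs.

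View $M$ as a multigraph on the clubs, with loops allowed. Orient it so that
indegree and outdegree differ by at most $1$ at each club. Each club then has
at most $h-2$ heads and at most $h-2$ tails, and a full club has exactly $h-2$
of each. Put the tails in $B$ and the heads in $A$. In each club, put just
enough uncovered positions in $A$ to make $h$. This is our final partition.

Let $za$ be an arc, and let $y$ be a sparse neighbor of both ends. Since
$z\in B$, one of the $h$ positions of its club that lie in $A$ is not adjacent
to $y$. Exchanging that position with $z$ gives another reachable partition.
There $y$ has one more neighbor in $A$, and $y$ is not heavy because there are
no links. So in the final partition $y$ has at most $4$ neighbors in $A$.

Let $F$ be a $6$-critical subgraph of $G[A]$. It omits every such $y$, so no
head is high in $F$. High vertices are heavy, so each high component is a
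clique of vertices with one club. If it has at least three vertices, then they
are uncovered positions of a club that is not full. Assign to each of them two
of its sparse neighbors. These lie in $F$ and are not heavy, so they are low.
Independence in the auxiliary graph shows that $F$ is scattered.
\end{proof}

\section{The Main Theorem}

Critical graphs whose high vertices induce only small cliques were studied
in~\cite{KK,Rhigh,KRS}. Kostochka and Yancey~\cite{KY1} treated the case of
independent high vertices by combining their edge bound with a kernel argument.
We follow their strategy for scattered graphs, using the following refinement
of their bound.

The \emph{$k$-Ore graphs} are generated from $K_k$ by the following operation.
Delete an edge $xy$ from one graph, split a vertex of another into two vertices
of positive degree, and identify these with $x$ and $y$.

\begin{thm}[Kostochka and Yancey~\cite{KY2}]\label{KY}
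If $k\ge6$ and $F$ is $k$-critical but not $k$-Ore, then
\[(k+1)(k-2)|V(F)|-2(k-1)|E(F)|\le k^2-5k+2.\]
\end{thm}

The next lemma is a special case of a lemma of Kierstead and Rabern~\cite{KR},
which extends the kernel argument of~\cite{KY1}. We include the short proof.

\begin{lemma}\label{kernel}
Let $F$ be $6$-critical with maximum degree $6$. Let $L$ be its set of low
vertices, and let $I$ be a nonempty independent set of high vertices. Then
fewer than $2|I|+|L|$ edges join $I$ to $L$.
\end{lemma}

\begin{proof}
Suppose not. Give the vertices of $I$ demand $2$ and those of $L$ demand $1$.
Choose a minimal nonempty $X\subseteq I\cup L$ that spans at least as many
$I$--$L$ edges as its total demand. By minimality, each subset of $X$ meets at
least as many of these edges as its demand. By Hall's Theorem we can orient
them so that each indegree is at least the demand. Orient each edge inside
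$X\cap L$ in both directions.

Every induced subdigraph has a kernel, that is, an independent set that
receives an arc from every other vertex. Indeed, if every $L$-vertex has an arc
to $I$, take the $I$-vertices. Otherwise take an $L$-vertex with no such arc,
delete it and its neighbors, and use induction.

A $5$-coloring of $F-X$ leaves each vertex of $X$ more colors than its
outdegree. Take the colors in turn, and use each on a kernel of the uncolored
vertices where it is available. This colors all of $F$, a contradiction.
\end{proof}

\begin{lemma}\label{noscatter}
The only scattered graph is $K_6$.
\end{lemma}

\begin{proof}
Suppose $F\ne K_6$ is scattered. It is not $6$-Ore, since the last operation
would create a vertex of degree at least $4+3$. Let $L$ be the set of low
vertices, and put $\ell=|L|$. Let $p$ vertices lie in high components of size
at least $3$, and let $q$ vertices lie in smaller high components.
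Theorem~\ref{KY} with $k=6$ gives
\begin{equation}\label{count}
3\ell-2p-2q\le8.
\end{equation}
The assignment gives $2p\le\ell$. If $q>0$, choose one vertex from each small
high component. Each has at least $5$ low neighbors, so Lemma~\ref{kernel}
shows that there are fewer than $\ell/3$ such components. Hence
$q\le2\lfloor(\ell-1)/3\rfloor$.

If $p=0$, then $\ell\ge5$, and the left side of \eqref{count} is at least
$(5\ell+4)/3>8$. So there is a high component of size $j\ge3$. One of its
vertices has $7-j$ low neighbors, and each of the others contributes two more.
Thus $\ell\ge j+5\ge8$. If $\ell\le9$, then $p=j\le\ell-5$ and $q\le4$, so the
left side of \eqref{count} is at least $\ell+2>8$. If $\ell\ge11$, it is at
least $(2\ell+4)/3>8$.

Therefore $\ell=10$, $p=5$, and $q=6$. The high components are a $5$-clique $K$
and three edges. Each low vertex has exactly one neighbor in $K$, and $F[L]$
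has $(50-10-30)/2=5$ edges. Repeatedly deleting vertices of degree at most $1$
from $F[L]$ leaves nothing, a cycle, or $K_4$ minus an edge. Mark one vertex of
the cycle, or the two vertices of degree $2$ in $K_4$ minus an edge.

Color $K$ with $1,\ldots,5$ so that the neighbors of marked vertices get colors
in $\{1,2\}$. Color the other high vertices with $1$ and $2$. From $\{3,4,5\}$,
each low vertex has at least two colors available, and each marked vertex has
three. We can color the cycle or $K_4$ minus an edge greedily with the marked
vertices last. We then color the deleted vertices in reverse order. So $F$ is
$5$-colorable, a contradiction.
\end{proof}

We can now prove both theorems from the introduction.

\begin{namedtwo}
If $\Delta(G)\le 11$ and every triangle of $G$ has at most $7$ common
neighbors, then $G$ is $10$-colorable.
\end{namedtwo}

\begin{proof}
Let $G$ be our minimal counterexample, and take an optimal partition $(A,B)$.
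By Lemmas~\ref{scatter} and~\ref{noscatter}, swaps lead to an optimal partition
in which $G[A]$ has no $6$-critical subgraph. So $G[A]$ is $5$-colorable. Now
release all fixed vertices and repeat the argument with the parts interchanged.
These swaps make $G[B]$ $5$-colorable and preserve $G[A]$ up to isomorphism.
Hence $\chi(G)\le10$, a contradiction.
\end{proof}

Let $\mathcal C_k$ be the set of graphs with $\chi=\Delta=k>\omega$ in which
deleting any vertex lowers $\chi$. We use two known reductions. Part (a) below
goes back to Kostochka~\cite{Kostochka} and Catlin, and is proved
in~\cite[Section~1]{CRequiv}. Part (b) is the main result on mules
in~\cite[Section~2]{CRequiv}.

\begin{lemma}\label{reduce}
Let $k\ge9$.
\begin{enumerate}
\item[(a)] If $\mathcal C_k$ is empty, then so is $\mathcal C_{k+1}$.
\item[(b)] If $G\in\mathcal C_k$ has the fewest vertices and, subject to that,
the most edges, then $G$ does not contain $K_3\vee E_{k-3}$ as a subgraph.
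\end{enumerate}
\end{lemma}

\begin{namedone}
Every graph with $\chi\ge\Delta\ge 11$ has $\omega\ge\Delta$.
\end{namedone}

\begin{proof}
By Brooks' Theorem, a counterexample with maximum degree $k$ has an induced
subgraph in $\mathcal C_k$. By Lemma~\ref{reduce}(a), the set $\mathcal C_{11}$
is then nonempty. By Lemma~\ref{reduce}(b), it contains a graph in which every
triangle has at most $7$ common neighbors. This contradicts
Theorem~\ref{eleven}.
\end{proof}

\section{The Remaining Cases}

For $\Delta\in\{9,10\}$, any division of $\Delta-1$ colors between two parts
leaves one part with at most four. Our proof then fails in two places. First,
the analogue of Lemma~\ref{noscatter} is false for four colors. The $5$-Ore
graph $O_5$ of~\cite{KRS} has maximum degree $5$ and only two vertices of that
degree, and these are nonadjacent. Second, a club with only four vertices is
too small for the counting in Lemma~\ref{manysafe}. We have not overcome these
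obstacles. By Lemma~\ref{reduce}, the full Borodin--Kostochka Conjecture would
follow from Theorem~\ref{eleven} with $11$, $7$, and $10$ replaced by $9$, $5$,
and $8$.

\end{document}
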